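\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Lemma}[Def]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Riem}{{\rm Riem}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\p}{\partial}
\allowdisplaybreaks[1]

\title[Propagation of optimal metric regularity]{Optimal metric regularity in General Relativity follows from the Einstein equations and regularity near a Cauchy surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The theory of optimal metric regularity smooths a gravitational metric by a coordinate transformation, provided its full Riemann tensor is known to be regular. The Einstein equations prescribe only the Ricci tensor. We prove that the rest of the hypothesis is needed only initially. Let $g$ be a locally Lipschitz solution of $G=\kappa T$ in dimension $n\geq3$, where $T$ is bounded and has $m+1$ covariant derivatives in $L^2$. If the Riemann tensor has $m$ covariant derivatives in $L^2$ near a Cauchy hypersurface, then it does so everywhere, and $g\in H^{m+2}$ in suitable coordinates near every point. No derivative is lost, no symmetry or gauge condition is assumed, and the Sobolev order required of $T$ is sharp. For $m=0$ the source may jump across finitely many colliding timelike shock fronts. Both results follow from a propagation theorem: the set on which the metric cannot be smoothed to $H^{m+2}$ is a union of inextendible causal curves. The proof alternates between the given coordinates, in which energy estimates hold, and an elliptic gauge, in which the curvature controls the metric.
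\end{abstract}

\maketitle

\section{Introduction}

A gravitational metric has optimal regularity in a coordinate system when its components are two derivatives smoother than its Riemann curvature. Weak solutions of the Einstein equations $G=\kappa T$ are often found in coordinates where this fails, as are the Lipschitz shock wave metrics of Groah and Temple \cite{GT}. Reintjes and Temple \cite{RT1} proved that if a connection $\Gamma$ and its curvature both lie in $W^{m,p}$, $m\geq1$, $n<p<\infty$, then $\Gamma\in W^{m+1,p}$ after a local coordinate transformation. They obtained the transformation from an elliptic system, the RT-equations. They later extended the result to $\Gamma\in L^{2p}$ with curvature in $L^p$, $p>\max\{n/2,2\}$, in \cite{RT2}. In \cite{RT3} they iterated it to reach the highest regularity that a connection in $L^p$, $p>n$, has in any atlas.

All of these theorems assume that the full Riemann tensor is regular wherever the metric is to be smoothed. The Einstein equations give only the Ricci tensor, and without symmetry the Weyl tensor is one of the unknowns. For Riemannian metrics the Ricci tensor suffices, by the theorem of DeTurck and Kazdan \cite{DK}. For Lorentzian metrics it does not, because a vacuum spacetime can carry an impulsive gravitational wave. We show that, for Lipschitz metrics and regular sources, singularities that arrive from the past are the only obstruction.

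Throughout, $\M$ is a smooth manifold of dimension $n\geq3$ and $g$ is a time-oriented, locally Lipschitz Lorentzian metric. Curvature is understood in the sense of distributions, and $H^k=W^{k,2}$. For a tensor field $A$ we write $A\in H^0_\nabla$ if $A\in L^2_\loc$, and $A\in H^{k+1}_\nabla$ if $A\in L^2_\loc$ and $\nabla A\in H^k_\nabla$. Causal curves are locally Lipschitz. Of a Cauchy hypersurface we use only that every inextendible causal curve meets it.

\begin{Thm}\label{Thm1}
Let $m\geq0$ be an integer, and let the locally Lipschitz metric $g$ solve $G=\kappa T$ with $T\in L^\infty_\loc\cap H^{m+1}_\nabla$. Assume $\Riem\in H^m_\nabla$ in some neighborhood of a Cauchy hypersurface. Then $\Riem\in H^m_\nabla$ on all of $\M$. Moreover, near each point there is a coordinate transformation $x\to y$, with Jacobian in $W^{1,p}$ for all $p<\infty$, such that
\[
g\in H^{m+2}\quad\text{and}\quad\Gamma\in H^{m+1}\qquad\text{in $y$-coordinates.}
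\]
\end{Thm}

Thus the curvature hypothesis of \cite{RT1,RT2,RT3} becomes a conclusion. The starting metric is only Lipschitz, whatever the value of $m$. In exchange, Theorem \ref{Thm1} is confined to Lorentzian metrics and to the exponent $p=2$, and it asks for one more derivative of the Ricci tensor than it yields for the Riemann tensor. Examples in Section \ref{Sec_appl} show that neither this derivative nor the initial hypothesis can be dropped.

The extra derivative is needed against sources that are singular along null hypersurfaces. It is not needed at shock fronts, which are timelike. We call a tensor field a \emph{shock wave source} if near each point it is a finite sum of terms
\begin{equation}\label{shock}
B\,\one_{\{\varphi>0\}}\one_{\{t>0\}},
\end{equation}
where $B\in H^1\cap L^\infty$, $\varphi\in C^{1,1}$ has spacelike gradient, and $t\in C^1$ has timelike gradient. Either indicator may equal one near the point. The second indicator lets fronts begin and end, as they do in a collision.

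\begin{Thm}\label{Thm2}
Let the locally Lipschitz metric $g$ solve $G=\kappa T$ with a shock wave source $T$. If $\Riem\in L^2_\loc$ near a Cauchy hypersurface, then the conclusions of Theorem \ref{Thm1} hold with $m=0$.
\end{Thm}

Shock fronts were previously smoothed for a single front \cite{Israel}, for collisions in spherical symmetry \cite{RT0}, and in general under an assumed bound on the Riemann tensor \cite{RT2}. Theorem \ref{Thm2} applies to collisions without symmetry and derives the curvature bound. Its conclusion, $g\in H^2$, is weaker than the $C^{1,1}$ or $W^{2,p}$ regularity obtained there, but it suffices for the Einstein equations to hold in the strong sense.

Both theorems follow from a statement that needs no global assumption. Let $\Sigma_m$ be the complement of the largest open set on which $\Riem\in H^m_\nabla$. We use the following hypotheses on the source.
\begin{enumerate}
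\item[$(H_0)$] Each point lies in a chart in which $\Ric_{bd}=g^{ac}\p_a\p_cw_{bd}$ for some functions $w_{bd}\in H^2$.
\item[$(H_m)$] For $m\geq1$: $\Ric\in L^\infty_\loc\cap H^{m+1}_\nabla$.
\end{enumerate}
Condition $(H_0)$ says that the source creates no singularity in the \emph{scalar} wave equation. It holds for shock wave sources, and in particular when $\Ric\in H^1_\loc\cap L^\infty_\loc$ (Lemma \ref{Lemma_shock}).

\begin{Thm}\label{ThmMain}
Assume $(H_m)$ for some $m\geq0$. Then every point of $\Sigma_m$ lies on an inextendible causal curve contained in $\Sigma_m$. A point admits a coordinate transformation as in Theorem \ref{Thm1} if and only if it lies outside $\Sigma_m$.
\end{Thm}

The earlier Lorentzian results of Anderson \cite{And1} and of Chen and LeFloch \cite{CL} also assume a bound on the full curvature. Anderson \cite{And2} raised the problem of replacing this bound by one on the Ricci tensor. His problem asks for uniform estimates without a Lipschitz assumption, and we do not solve it in that form; see \cite{Chen} for recent work in that direction. Braun \cite{Braun} recently constructed an elliptic gauge for H\"older metrics and applied it to isometries. On the hyperbolic side, \cite{KRS,LR} construct rough vacuum solutions in special gauges, and the breakdown criteria of \cite{KR,Wang} are a priori estimates for solutions already known to be regular. Bony's propagation theorem \cite{Bony81} requires a determined system and more regularity than we have. Here the weak solution is given in arbitrary coordinates, and no existence or uniqueness theorem for the Einstein equations is used. To our knowledge, Theorems \ref{Thm1}--\ref{ThmMain} are the first results that propagate finite Sobolev regularity of the curvature for general Lipschitz solutions with arbitrary sources.

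The difficulty is that the proof needs two properties which we have only in different coordinate systems. In the given coordinates $x$ the connection is bounded, as energy estimates require, but the curvature does not control the metric. In an elliptic gauge $y$ the curvature controls the metric, but the connection is only in $BMO$. We therefore truncate the metric at frequency $N$ in $y$-coordinates and estimate the result in $x$-coordinates. A first estimate bounds the discarded high frequencies and gives regularity with a small loss. A second estimate, for the curvature of the truncated metric, removes the loss.

Several ideas are borrowed. Using the Euclidean coordinate Laplacian to obtain ellipticity in any signature is the central idea of \cite{RT1}. The linearized wave gauge and the reading of the Bianchi identities as Maxwell equations are classical \cite{CB}. We treat unbounded coefficients as Yudovich did \cite{Yud}, with a loss of derivatives as in \cite{BC,CoLe}. The comparison in the second estimate is modelled on the abstract Cauchy--Kowalewski theorem \cite{Nir}. The passage from hypersurfaces to curves follows \cite{Bony69}.

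Section \ref{Sec_prelim} fixes notation and collects standard tools. In Section \ref{Sec_gauge} we construct the elliptic gauge and state a local form of Theorem \ref{ThmMain}. Section \ref{Sec_scheme} sets up the approximation scheme and states the technical lemmas. Section \ref{Sec_conv} deduces the local theorem from these lemmas, which are proved in Section \ref{Sec_proofs}. Section \ref{Sec_main} completes the proof of Theorem \ref{ThmMain}, and Section \ref{Sec_appl} treats shock waves, the initial value problem and sharpness.

\section{Preliminaries}\label{Sec_prelim}

We write $\eta$ for the Minkowski metric, $B_R$ for the ball of radius $R$ about the origin, and $W^{k,\infty-}$ for $\bigcap_{p<\infty}W^{k,p}_\loc$. For a symmetric tensor $h$, set
\[
\gamma_{a,bc}(h)=\tfrac12(\p_bh_{ac}+\p_ch_{ab}-\p_ah_{bc}),\qquad S_{abcd}(h)=\p_c\gamma_{a,db}(h)-\p_d\gamma_{a,cb}(h).
\]
The operator $S$ is linear, has constant coefficients, and annihilates $\p_aX_b+\p_bX_a$. With $\gamma=\gamma(g)$, the curvature is
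\begin{equation}\label{curv}
R_{abcd}=S_{abcd}(g)+g^{ef}(\gamma_{e,da}\gamma_{f,cb}-\gamma_{e,ca}\gamma_{f,db}),\qquad \Ric_{bd}=g^{ac}R_{abcd}.
\end{equation}
For any symmetric matrix $A^{ac}$,
\begin{equation}\label{trace}
2A^{ac}S_{abcd}(h)=-A^{ac}\p_a\p_ch_{bd}+A^{ac}\big(\p_b\gamma_{d,ac}(h)+\p_d\gamma_{b,ac}(h)\big).
\end{equation}

Multiplication by functions in $W^{1,\infty-}$ preserves $H^{1}_\loc$ and $H^{-1}_\loc$. So \eqref{curv} makes sense for $g\in W^{1,\infty-}$. By smooth approximation, the curvature and the classes $H^k_\nabla$ are covariant under diffeomorphisms $\phi\in W^{2,\infty-}$. We also have $\gamma_{a,bc}(\phi^*h)=(\phi^*\gamma(h))_{a,bc}+h_{ij}\p_a\phi^i\p_b\p_c\phi^j$. The third derivatives of $\phi$ cancel in $S$, and hence for $h\in H^1_\loc$
\begin{equation}\label{transf}
S(\phi^*h)=\phi^*S(h)+O\big(|\p^2\phi||\p h|+|\p^2\phi|^2|h|\big).
\end{equation}

A \emph{monomial of weight $w$} is a smooth function of $g$ times a product $\p^{j_1}u_1\cdots\p^{j_l}u_l$ with $\sum j_i=w$. Here each $u_i$ is a component of $\p g$ or, where indicated, of $\Ric$. Differentiating \eqref{curv} gives
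\begin{equation}\label{cov}
\nabla^k\Riem=\p^kS(g)+W_k,
\end{equation}
where $W_k$ is a sum of monomials of weight at most $k$. The Gagliardo--Nirenberg inequality states that if $u\in H^\alpha_\loc\cap W^{0,\infty-}$ and $j\leq\alpha$, then $\p^ju\in L^q_\loc$ for $q<2\alpha/j$. H\"older's inequality then gives the following.

\begin{Lemma}\label{Lemma_mon}
Let all $u_i$ lie in $H^\alpha_\loc\cap W^{0,\infty-}$. A monomial of weight $\alpha$ lies in $L^q_\loc$ for every $q<2$. A monomial of weight less than $\alpha$ lies in $L^q_\loc$ for some $q>2$.
\end{Lemma}

Fix a smooth function $\chi$ with $\chi(\xi)=1$ for $|\xi|\leq1$ and $\chi(\xi)=0$ for $|\xi|\geq2$, and let $P_N$ be the Fourier multiplier $\chi(\xi/N)$. The letters $N,M,\Lambda$ denote powers of two. Suppose a symbol satisfies $|\p^ja(\xi)|\leq C_j(N+|\xi|)^{-j}$ for all $j$. Integration by parts shows that the $j$-th derivatives of its kernel are $O(|y|^{-n-j}(N|y|)^{-K})$ for every $K\geq1$. This has the following consequence.

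\begin{Lemma}\label{Lemma_loc}
The multiplier $a(D)$ is bounded on $L^2$. Suppose $u$ is bounded in some $H^{-j}(\R^n)$ by a power of $N$ and vanishes within distance $N^{-2/3}$ of a bounded set. Then on that set, $a(D)u$ and its derivatives are $O(N^{-K})$ for every $K$.
\end{Lemma}

We call such errors \emph{negligible}. The corresponding $L^2$ statement also holds for convolution with $N^nk(N\,\cdot)$, where $k$ is any rapidly decreasing function. We use the standard theory of singular integrals and $BMO$ from \cite{Stein}. We also use Friedrichs' lemma: if $a$ is Lipschitz, $u\in L^2$, and a subscript $\delta$ denotes mollification, then $a\,\p u_\delta-(a\,\p u)_\delta$ and $(a_\delta-a)\p u_\delta$ tend to zero in $L^2$.

Finally we need the viability theorem \cite[Ch.~4, Thm.~2.4]{CLSW}. A vector $\nu\neq0$ is a \emph{proximal normal} to a closed set $K$ at $x\in K$ if, for some $s>0$, the open ball of radius $s|\nu|$ about $x+s\nu$ misses $K$.

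\begin{Thm}\label{Thm_viab}
Let $K\subset\R^n$ be closed. Let $\mathcal F$ be a bounded, upper semicontinuous set-valued map with nonempty compact convex values. Suppose $\min_{v\in\mathcal F(x)}\nu\cdot v\leq0$ for every $x\in K$ and every proximal normal $\nu$ at $x$. Then from each point of $K$ starts a solution of $\dot x\in\mathcal F(x)$ that stays in $K$.
\end{Thm}

\section{Reduction to an elliptic gauge}\label{Sec_gauge}

In Sections \ref{Sec_gauge}--\ref{Sec_proofs}, $g$ is a metric on $\R^n$ whose components in $x$-coordinates satisfy
\begin{equation}\label{normal}
\|g-\eta\|_{W^{1,\infty}}\leq\epsilon,\qquad g=\eta\ \text{ outside }B_{40}.
\end{equation}
Near any point of $\M$ this can be arranged by an affine change of coordinates, a constant rescaling of $g$, and a cutoff outside $B_{30}$. Constants $C_*$, and those implicit in pointwise bounds $O(\cdot)$, depend only on $n$ and $m$. Constants $C$ may also depend on $g$, but never on a frequency or on the parameter $\tau$ below.

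\begin{Prop}\label{Prop_gauge}
If $\epsilon$ is small, there is a diffeomorphism $x=\phi(y)$ of $\R^n$, with $\|\phi-{\rm id}\|_{C^{1,1/2}}\leq C_*\epsilon$, such that in $y$-coordinates
\begin{equation}\label{gauge}
\sum_a\gamma_{c,aa}(g)=0.
\end{equation}
In these coordinates $g-\eta\in L^2$, and $\Xi=|\p^2\phi|+|\p g|$ satisfies
\begin{equation}\label{Xi}
\|\Xi\|_{L^p}\leq C_*\epsilon\,p\quad(2\leq p<\infty),\qquad\|\p g\|_{BMO}\leq C_*\epsilon .
\end{equation}
\end{Prop}

\begin{proof}
By the transformation law for connections, \eqref{gauge} is equivalent to
\begin{equation}\label{harm}
\Delta\phi^k=-\sum_a\Gamma^k_{ij}(\phi)\,\p_a\phi^i\p_a\phi^j,
\end{equation}
where $\Gamma$ is taken in $x$-coordinates. Consider the convex set of maps with $\|\phi-{\rm id}\|_{C^1(\bar B_{50})}\leq1/100$. These maps are uniformly bi-Lipschitz. For them the right hand side of \eqref{harm} is $O(\epsilon)$ and is supported in $B_{41}$. It depends continuously on $\phi$ in $L^p$ for $p<\infty$, as one sees by approximating $\Gamma$ in $L^p$ by continuous functions. Its Newtonian potential is $O(\epsilon)$ in $C^{1,1/2}(\R^n)$. Schauder's theorem therefore gives a fixed point, $\phi={\rm id}+\text{potential}$. This formula extends $\phi$ to a diffeomorphism of $\R^n$ that solves \eqref{harm}. At infinity $\p\phi-I=O(|y|^{1-n})$, so $g-\eta\in L^2$.

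The Calder\'on--Zygmund estimates give \eqref{Xi} for $\p^2\phi$ in place of $\Xi$ and $\p g$. In $y$-coordinates, $\p g$ is the sum of a compactly supported $O(\epsilon)$ function and of products of $\p^2\phi$ with bounded $C^{1/2}$ functions. Multiplication by the latter is bounded on $BMO\cap L^2$. This proves \eqref{Xi}.
\end{proof}

Condition \eqref{gauge} is linear with constant coefficients. By \eqref{trace} with $A^{ac}=\delta^{ac}$,
\begin{equation}\label{ell}
\Delta h_{bd}=-2\sum_aS_{abad}(h)
\end{equation}
holds for $h=g$, and also for every $h$ obtained from $g$ by a Fourier multiplier.

\begin{Lemma}\label{Lemma_ell}
On any open set, the following hold in $y$-coordinates.
\begin{enumerate}
\item[(i)] $\Riem\in H^m_\nabla$ if and only if $g\in H^{m+2}_\loc$. The ``if'' part holds in all coordinates in which $g\in W^{1,\infty-}$.
\item[(ii)] If $m\geq1$, $g\in H^{m+1}_\loc$ and $\Ric\in L^\infty_\loc\cap H^{m+1}_\nabla$, then $\Ric\in H^{m+1}_\loc$.
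\end{enumerate}
\end{Lemma}

\begin{proof}
(i) If $g\in H^{m+2}_\loc$, then $W_k\in L^2_\loc$ for $k\leq m$ by Lemma \ref{Lemma_mon}. Conversely, suppose $g\in H^{k+1}_\loc$ and $\Riem\in H^k_\nabla$. Identity \eqref{cov} holds by approximation, with $W_k\in L^q_\loc$ for all $q<2$. By \eqref{ell}, $g\in W^{k+2,q}_\loc$, so $\p g\in H^{k+1/2}_\loc$. Then $W_k\in L^2_\loc$, and \eqref{ell} gives $g\in H^{k+2}_\loc$. Now use induction on $k$, starting from $k=0$.

(ii) Suppose $\Ric\in H^j_\loc$ with $0\leq j\leq m$. The difference $\nabla^{j+1}\Ric-\p^{j+1}\Ric$ consists of monomials of weight less than $j$ and of terms $\p^i\p g\cdot\p^{j-i}\Ric$. By Lemma \ref{Lemma_mon}, $\Ric\in W^{j+1,q}_\loc$ for $q<2$, so $\Ric\in H^{j+1/2}_\loc$. The terms with $i<j$ then lie in $L^2_\loc$. So does the term with $i=j$, because $\Ric$ is bounded. Hence $\Ric\in H^{j+1}_\loc$.
\end{proof}

Write $y=(y^0,y')$ and introduce the convex domains
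\[
\Omega_\tau=\{-\tau<y^0<\tau-\tfrac12|y'|\},\qquad\PP=\Omega_4\cap\{y^0<1\}.
\]
Then $B_{1/2}\subset\Omega_1\subset\PP$ and $\Omega_5\subset B_{21}$. The local form of Theorem \ref{ThmMain} is the following.

\begin{Thm}\label{Thm_local}
There is $\epsilon=\epsilon(n,m)>0$ with the following property. Let $g$ satisfy \eqref{normal}, and assume $(H_m)$ on the $x$-ball $B_{30}$, with $x$ as the chart if $m=0$. Assume $\Riem\in H^m_\nabla$ on $B_{30}\cap\{x^0<5/4\}$. If $m\geq1$, assume also $\Riem\in H^{m-1}_\nabla$ on $B_{30}$. Then $g\in H^{m+2}_\loc(\Omega_2)$ in $y$-coordinates.
\end{Thm}

We assume these hypotheses until the end of Section \ref{Sec_proofs}. By Lemma \ref{Lemma_ell}, in $y$-coordinates $g\in H^{m+2}$ near $\overline\PP$. If $m\geq1$, then also $\Ric\in H^{m+1}\cap L^\infty$ near $\overline{\Omega}_5$.

\section{The approximation scheme}\label{Sec_scheme}

The multipliers $P_N$ always act in $y$-coordinates. We write $\|u\|_\tau=\|u\|_{L^2(\Omega_\tau)}$. The $x$-components and $y$-components of a tensor have comparable $L^2$ norms. For $1\leq\tau\leq4$ they also have comparable $H^1(\Omega_\tau)$ norms, by the Sobolev inequality and \eqref{Xi}.

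The symbol $\tau^+$ stands for $\tau+O(N^{-2/3})$, and its value may increase from line to line. For large $N$ we have $\tau^+\leq\tau+N^{-1/2}$. Lemma \ref{Lemma_loc} gives $\|a(D)u\|_\tau\leq C_*\|u\|_{\tau^+}$ up to a negligible error. We refer to this as \emph{locality}.

Define
\[
g_N=P_Ng,\qquad h_N=g-g_N,\qquad\Theta_N=|\p h_N|+N|h_N|.
\]
By \eqref{Xi}, $\Theta_N$ is bounded in $L^p(\R^n)$ for each $2\leq p<\infty$, and
\begin{equation}\label{sup}
N|h_N|\leq C_*\epsilon,\qquad|\p g_N|\leq C_*\epsilon\log N,\qquad|\p^{j+1}g_N|\leq C_j\epsilon N^j\quad(j\geq1).
\end{equation}
Chebyshev's inequality with $p=8(2m+4)\log N$ shows that $\Xi\leq C_*\epsilon\log N$ outside a set of measure $N^{-8(2m+4)}$. Using H\"older's inequality on that set, we get
\begin{equation}\label{Yud}
\|\Xi u\|_\tau\leq C_*\epsilon\log N\,\|u\|_\tau+CN^{-2m-4}\|u\|_{L^4(\R^n)}.
\end{equation}

We estimate two quantities, the high frequency tail of the metric and the energy of its truncation:
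\[
Y(N,\tau)=\|\Theta_N\|_\tau,\qquad E(N,\tau)=\|\p^mS(g_N)\|_\tau .
\]
Since $g\in H^{m+2}$ near $\overline\PP$, on a fixed neighborhood of $\overline\PP$ we have
\begin{equation}\label{data}
\|\Theta_N\|_{L^2}\leq CN^{-m-1},\qquad\|\p^mS(g_N)\|_{L^2}\leq C.
\end{equation}

The hyperbolic estimates are made in $x$-coordinates. On differential forms, let $\sigma^a=dx^a\wedge{}+g^{ab}\iota_{\p_b}$, so that $\sigma^a\sigma^b+\sigma^b\sigma^a=2g^{ab}$. Put
\[
\D F=\p_a(\sigma^aF).
\]
On tensor valued forms, $\D$ acts on each tensor component. The antisymmetric part of $\sigma^a\sigma^b$ is Lipschitz, so for $z\in H^1_\loc$
\begin{equation}\label{square}
\D(\sigma^b\p_bz)=\p_a(g^{ab}\p_bz)+O(|\p z|).
\end{equation}

\begin{Lemma}\label{Lemma_energy}
Let $\D$ be formed with any metric within distance $\epsilon$ of $\eta$ in $W^{1,\infty}$. For $F\in H^1_\loc$ and $\tau\leq4$,
\[
\|F\|_\tau\leq C_*\|F\|_{L^2(\PP\cap\Omega_\tau)}+C_*\int_0^\tau\|\D F\|_s\,ds.
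\]
The first term on the right can be omitted if $F$ vanishes for $y^0\leq0$.
\end{Lemma}

The next lemma is an $H^1$ estimate, modulo linear gauge transformations, for the principal part of the Einstein equations.

\begin{Lemma}\label{Lemma_lin}
Let $h\in H^1_\loc$ and $v\in H^2_\loc$ be symmetric tensors. Suppose that in $x$-coordinates
\[
g^{ac}S_{abcd}(h)=f_{bd}+g^{ac}\p_a\p_cv_{bd}\quad\text{on }\Omega_4,\qquad f\in L^2(\Omega_4).
\]
Then for $1\leq\tau<4$ there is $\tilde h\in H^1(\Omega_\tau)$ with $S(\tilde h)=S(h)$ on $\Omega_\tau$ and
\[
\|\tilde h\|_{H^1(\Omega_\tau)}\leq C_*\Big(\|h\|_{H^1(\PP)}+\|v\|_{H^1(\Omega_4)}+\int_0^\tau\|f\|_s\,ds\Big).
\]
\end{Lemma}

The last two lemmas bound the error of the scheme and the contribution of the source.

\begin{Lemma}\label{Lemma_cons}
Let $G_N=P_N\Ric(g)-\Ric(g_N)$. There is a power of two $C_0=C_0(m)\geq4$ such that, for $\tau\leq4$ and large $N$,
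\[
\sum_{j\leq m}N^{-j}\|\p^jG_N\|_\tau\leq C_*\epsilon\log N\;Y(N/C_0,\tau^+)+CN^{-m-1}.
\]
\end{Lemma}

\begin{Lemma}\label{Lemma_source}
If $m\geq1$, then $\|(1-P_N)\Ric\|_{L^2(\Omega_4)}\leq CN^{-m-1}$. If $m=0$, the $x$-components of $P_N\Ric$ have the form $g^{ac}\p_a\p_cw^N+r^N$ on $\Omega_4$, where
\[
\|w^N\|_{H^2(\Omega_4)}\leq C,\qquad\|w^N-w\|_{H^1(\Omega_4)}\leq\frac CN,\qquad\|r^N\|_{L^2(\Omega_4)}\leq C\frac{\log N}N .
\]
\end{Lemma}

\section{Convergence of the scheme and Proof of Theorem \ref{Thm_local}}\label{Sec_conv}

We first obtain the desired regularity up to a small loss. This step fixes $\epsilon$.

\begin{Prop}\label{Prop_loss}
If $\epsilon=\epsilon(n,m)$ is small enough, then $\p g\in H^{m+19/20}_\loc(\Omega_3)$ in $y$-coordinates.
\end{Prop}

\begin{proof}
Subtract the formulas \eqref{curv} for $g$ and $g_N$, and use \eqref{sup}. In $y$-coordinates this gives
\[
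g^{ac}S_{abcd}(h_N)=\big((1-P_N)\Ric+G_N\big)_{bd}+O\big((\Xi+\epsilon\log N)\Theta_N\big).
\]
By \eqref{transf}, the same equation holds in $x$-coordinates, with the additional error $O(\Xi\Theta_N+N^{-1}\Xi^2\Theta_N)$. Since $h_N=(1-P_N)h_{N/C_0}$, locality gives $Y(N,s)\leq C_*Y(N/C_0,s^+)$ up to a negligible error.

We apply Lemma \ref{Lemma_lin} to $h_N$, with $v=w-w^N$ if $m=0$ and $v=0$ otherwise. By \eqref{Yud} and Lemmas \ref{Lemma_cons} and \ref{Lemma_source},
\[
\|f\|_s\leq CN^{-m-1}\log N+C_*\epsilon\log N\;Y(N/C_0,s^+).
\]
Fix $1\leq\tau\leq7/2$. In view of \eqref{data}, we obtain a tensor $\tilde h$ on $\Omega_{\tau^+}$ whose $H^1$ norm is at most
\[
I=CN^{-m-1}\log N+C_*\epsilon\log N\int_0^{\tau^+}Y(N/C_0,s)\,ds .
\]

Now return to $y$-coordinates. Let $1/r=1/2+1/(2n)$. Apply \eqref{transf} to $h_N-\tilde h$, and use \eqref{Xi}. On $\Omega_{\tau^+}$ we get
\[
S(h_N)=S(\tilde h)+\mathcal E,\qquad\|\mathcal E\|_{L^r}\leq C_*\big(I+Y(N,\tau^+)\big).
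\]
The spectrum of $h_N$ lies in $|\xi|\geq N$. By \eqref{ell}, $(\p h_N,Nh_N)=\mathcal A\,S(h_N)$ for a multiplier $\mathcal A$ whose symbol has $j$-th derivatives $O((N+|\xi|)^{-1-j})$. The operator $\mathcal A\p$ is bounded on $L^2$. Since $L^r\subset H^{-1/2}$, the norm of $\mathcal A:L^r\to L^2$ is at most $C_*N^{-1/2}$. Extend $\gamma(\tilde h)$ and $\mathcal E$ by zero outside $\Omega_{\tau^+}$. By Lemma \ref{Lemma_loc}, the remaining part of $S(h_N)$ makes a negligible contribution on $\Omega_\tau$. Hence, for large $N$ and with $d=N^{-1/2}$,
\begin{equation}\label{rec1}
\begin{split}
Y(N,\tau)\leq{}&CN^{-m-1}\log N+C_*N^{-1/2}\,Y(N/C_0,\tau+d)\\
&+C_*\epsilon\log N\int_0^{\tau+d}Y(N/C_0,s)\,ds .
\end{split}
\end{equation}
For $\tau\leq1$ this also holds, by \eqref{data}.

Let $\beta=1/100$. We claim that for some $A$ and all $N$,
\begin{equation}\label{claim}
Y(N,\tau)\leq A\,N^{-m-1+\beta(1+\tau)}\qquad\text{for }0\leq\tau\leq3+N^{-1/2}.
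\end{equation}
For $\tau$ in this range, $\tau+d\leq3+(N/C_0)^{-1/2}$. So if \eqref{claim} holds for $N/C_0$, we may insert it in \eqref{rec1}. The integration in $s$ gains a factor $(\beta\log N)^{-1}$, and $N^{\beta d}\leq2$. We obtain \eqref{claim} for $N$ with $A$ replaced by
\[
CN^{-\beta}\log N+2C_*C_0^{m+1}\big(N^{-1/2}+\epsilon/\beta\big)A .
\]
Choose $\epsilon$ and $N_0$ so that the coefficient of $A$ is at most $1/2$ for $N\geq N_0$. Then choose $A$ so large that the first term is at most $A/2$ and that \eqref{claim} holds for $N<N_0$. The claim follows by induction.

By \eqref{claim} and locality, on compact subsets of $\Omega_3$ the $H^j$ norm of $\p(g_{2N}-g_N)$ is $O(N^{j-m-1+4\beta})$ for every $j\geq0$. Since $4\beta<1/20$, interpolation and summation over $N$ complete the proof.
\end{proof}

In particular,
\begin{equation}\label{apriori}
E(N,\tau)\leq CN^{1/20}\qquad\text{for }\tau\leq5/2.
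\end{equation}
The loss comes from the factor $\log N$ in \eqref{rec1}. To remove it we use the Bianchi identities, which are covariant. In them the logarithm survives only in the error $G_N$, and this error enters under a derivative. Define
\[
E^*(\Lambda,\tau)=\sup_{M\geq\Lambda/C_0}(\Lambda/M)^{1/2}E(M,\tau).
\]

\begin{Lemma}\label{Lemma_Bianchi}
Let $\bar g=g_\Lambda$, let $\bar\nabla$ be its connection, and regard $U=\bar\nabla^m\Riem(\bar g)$ as a $2$-form in its last two indices. On $\Omega_{5/2}$ we have
\begin{align*}
U&=\p^mS(g_\Lambda)+W&&\text{in $y$-coordinates},\\
\D(U-F_0)&=f+\p_ak^a&&\text{in $x$-coordinates}.
\end{align*}
Here $W$ and $F_0$ are bounded in $L^2(\Omega_{5/2})$ uniformly in $\Lambda$. For $\tau\leq9/4$ and large $\Lambda$,
\[
\|f\|_\tau+\frac{\Lambda}{\log\Lambda}\|k\|_\tau\leq C\big(1+E^*(\Lambda,\tau^+)\big),
\]
where $\tau^+=\tau+O(\Lambda^{-2/3})$.
\end{Lemma}

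\begin{proof}[Proof of Theorem \ref{Thm_local}]
For large $N$, let $\ell$ be the power of two with $\log N\leq\ell<2\log N$. We use three frequencies: $N$, $N\ell$ and $\Lambda=N\ell^2$. Let $F=U-F_0$ be as in Lemma \ref{Lemma_Bianchi}, so that $\|F\|_s\leq C(1+E^*(\Lambda,s))$. Let $F'=\rho*F$ be its mollification \emph{in $x$-coordinates} at scale $(N\ell)^{-1}$. Then
\[
\D F'=\rho*f+\p_a\rho*k^a+\p_a[\sigma^a,\rho*]F .
\]
Since $\sigma^a$ is Lipschitz, the last term is bounded by $C\|F\|_{s^+}$ in $L^2(\Omega_s)$. The second term is bounded by $CN\ell\|k\|_{s^+}$, and $N\ell\log\Lambda/\Lambda\leq C$. Lemma \ref{Lemma_energy} and \eqref{data} give
\[
\|F'\|_\tau\leq C+C\int_0^{\tau^+}E^*(\Lambda,s)\,ds .
\]

Moreover $F-F'$ is an $x$-divergence $\p k'$, with $\|k'\|_\tau\leq C(N\ell)^{-1}\|F\|_{\tau^+}$. In $y$-coordinates it takes the form $\p k''+O(\Xi|k'|)$, with $|k''|\leq C|k'|$. Thus
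\[
\p^mS(g_\Lambda)=F'+F_0-W+\p k''+O(\Xi|k'|).
\]
We apply $P_N$, which turns the left hand side into $\p^mS(g_N)$. On $L^2$ the operator $P_N\p$ has norm at most $CN$. The operator $P_N\Xi$ has norm at most $CN^{1/2}$, because $\Xi\cdot L^2\subset L^r\subset H^{-1/2}$. By locality, for $\tau\leq2$ and $d=N^{-1/2}$,
\begin{equation}\label{rec2}
E(N,\tau)\leq C+\frac C\ell E^*(\Lambda,\tau+d)+C\int_0^{\tau+d}E^*(\Lambda,s)\,ds .
\end{equation}

This inequality has no logarithm in front of the integral, but it refers to higher frequencies. For $\lambda,\delta>0$ put
\[
Z(N,\tau)=e^{\lambda\tau}+\delta N^{(1+\tau)/16},\qquad A_\delta=\sup\frac{E(N,\tau)}{Z(N,\tau)},
\]
where the supremum is over $N\geq N_0$ and $0\leq\tau\leq2-2N^{-1/2}$. By \eqref{apriori}, $A_\delta$ is finite. Take $N_0$ so large that $\Lambda/C_0\geq4N$ for $N\geq N_0$. If $(N,\tau)$ is in the above range, then so is $(M,s)$ whenever $M\geq\Lambda/C_0$ and $0\leq s\leq\tau+d$. As $(1+s)/16\leq1/4$, it follows that
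\[
E^*(\Lambda,s)\leq CA_\delta\big(e^{\lambda s}+\delta\,\ell^{1/2}N^{(1+s)/16}\big).
\]
Inserting this in \eqref{rec2} yields
\[
E(N,\tau)\leq C+CA_\delta\Big[\Big(\frac1\ell+\frac1\lambda\Big)e^{\lambda d}+\Big(\frac1{\ell^{1/2}}+\frac{\ell^{1/2}}{\log N}\Big)N^{d/16}\Big]Z(N,\tau).
\]
Choose first $\lambda$ and then $N_0$, both independent of $\delta$, so that $C[\,\cdots]\leq1/2$. Since $Z\geq1$, we get $A_\delta\leq C+A_\delta/2$, that is, $A_\delta\leq2C$.

Letting $\delta\to0$ gives $E(N,\tau)\leq2Ce^{2\lambda}$. Letting $N\to\infty$ gives $\p^mS(g)\in L^2(\Omega_2)$. By \eqref{ell}, $g\in H^{m+2}_\loc(\Omega_2)$.
\end{proof}

\section{Proofs of technical Lemmas}\label{Sec_proofs}

Fix a smooth function $\zeta(x^0)$ with $\zeta=0$ for $x^0\leq1/4$ and $\zeta=1$ for $x^0\geq3/4$. For small $\epsilon$, $\zeta$ vanishes where $y^0\leq0$, and $\zeta=1$ on $\Omega_4\setminus\PP$.

\subsection{The energy estimate - Proof of Lemma \ref{Lemma_energy}}

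Let $e^0,\dots,e^{n-1}$ be the Lipschitz orthonormal coframe obtained from the $dx^a$ by the Gram--Schmidt process. Give forms the inner product in which the wedge products of the $e^a$ are orthonormal, and write $\sigma(\xi)=\xi_a\sigma^a$. Then $\sigma(e^0)$ is skew with square $-1$, and the other $\sigma(e^i)$ are symmetric. So $A(\xi)=-\sigma(e^0)\sigma(\xi)$ is symmetric. It satisfies $A(\xi)\geq\xi_0-|\xi'|$, with components taken in the coframe. Consequently
\begin{equation}\label{div}
\p_a\langle A(dx^a)F,F\rangle=O\big(|F|^2+|F||\D F|\big).
\end{equation}
For small $\epsilon$, the function $\vartheta=y^0+\frac12|y'|$ satisfies $A(d\vartheta)\geq1/4$ almost everywhere.

Suppose $F$ vanishes for $y^0\leq0$. Then on the support of $F$ the sets $\{\vartheta<\tau\}$ and $\Omega_\tau$ agree. Test \eqref{div} with $\omega(\vartheta)$, where $\omega$ decreases linearly from $1$ to $0$ on $[\tau,\tau+\delta]$ and is constant elsewhere. We find that $J(\tau)=\int_{\Omega_\tau}|F|^2dx$ is Lipschitz and that
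\[
J'\leq C_*\big(J+\|\D F\|_\tau J^{1/2}\big).
\]
Gronwall's inequality for $J^{1/2}$ proves the estimate. For general $F$, apply this to $\zeta F$. \qed

\subsection{The linearized equations - Proof of Lemma \ref{Lemma_lin}}

Replace $h$ and $v$ by $\zeta h$ and $\zeta v$. This changes $f$ into $\zeta f$ plus terms that are supported in $\PP$ and bounded by the $H^1(\PP)$ norms of $h$ and $v$. The part $(1-\zeta)h$ can be added to $\tilde h$ at the end. So we may assume that $h$ and $v$ vanish for $x^0\leq1/4$, and prove the estimate without the first term.

Mollify $g$, $h$ and $v$. By Friedrichs' lemma the mollified fields satisfy the same equation, with a right hand side $f^\delta$ that converges to $f$ in $L^2_\loc(\Omega_4)$. It therefore suffices to prove the estimate for smooth fields, with constants that depend only on the Lipschitz bound for $g$, and then to take a weak limit of $\tilde h$.

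For smooth fields, solve the linear wave equation
\[
g^{ac}\p_a\p_cX_d=-g^{ac}\gamma_{d,ac}(h),\qquad X=0\ \text{ for }x^0\leq1/8,
\]
and put $\tilde h_{ab}=h_{ab}+\p_aX_b+\p_bX_a$. Then $S(\tilde h)=S(h)$ and $g^{ac}\gamma_{d,ac}(\tilde h)=0$. Differentiating the latter identity gives $g^{ac}\p_b\gamma_{d,ac}(\tilde h)=O(|\p\tilde h|)$. By \eqref{trace}, $z=\tilde h+2v$ satisfies
\[
\p_a(g^{ac}\p_cz)=-2f+O(|\p z|+|\p v|).
\]
Regard each component of $z$ as a $0$-form. Apply Lemma \ref{Lemma_energy} to $dz=\sigma^b\p_bz$, using \eqref{square}. Gronwall's inequality gives
\[
\|\p z\|_\tau\leq C_*\|v\|_{H^1(\Omega_4)}+C_*\int_0^\tau\|f\|_s\,ds.
\]
Finally $\|z\|_\tau\leq C_*\|\p z\|_\tau$, since $z$ vanishes for $y^0\leq0$. \qed

\subsection{The error of the scheme - Proof of Lemma \ref{Lemma_cons}}

We first choose $C_0$ so that
\begin{equation}\label{band}
\|(1-P_{C_0M})\Ric(g_M)\|_{H^m(\R^n)}\leq CM^{-m-1}.
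\end{equation}
Let $M'$ be a power of two comparable to $M^{1/2}$, and put $A=g_{M'}^{-1}$ and $k=g_M-g_{M'}$. By \eqref{sup}, $|\p^jA|\leq C_jM^{j/2}$ and $|\p^jk|\leq C_jM^{j-1/2}$. In particular $A-P_MA$ is negligible in $C^m$. For any integer $J$,
\[
g_M^{-1}=\sum_{l<J}(-Ak)^lA+(-Ak)^Jg_M^{-1},
\]
and the last term is $O(M^{m-J/2})$ in $C^m$. So, up to an error of this size, $g_M^{-1}$ equals a bounded matrix with spectrum in $|\xi|\leq4JM$. Substitute this matrix for $g_M^{-1}$ in \eqref{curv}. The result has spectrum in $|\xi|\leq12JM$. It differs from $\Ric(g_M)$ by $O(M^{3m+2-J/2})$ in $H^m$. This proves \eqref{band}, with $J=8m+6$ and any power of two $C_0\geq12J$.

Now let $M=N/C_0$. Let $k$ be either $h_M$ or $P_Nh_M$, so that $g'=g_M+k$ is $g$ or $g_N$. In both cases $|k|\leq C_*\epsilon/N$ and $|\p k|\leq C_*(\Xi+\epsilon\log N)$. Write the term $(g'^{-1}-g_M^{-1})S(k)$ in divergence form. Then \eqref{curv} and \eqref{sup} give
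\[
\Ric(g')-\Ric(g_M)=g_M^{-1}S(k)+\p\mathcal E_1+\mathcal E_0,
\]
where $\mathcal E_1$ consists of products of $g'^{-1}-g_M^{-1}$ with $\p k$, and
\[
|\mathcal E_1|\leq C_*\epsilon N^{-1}|\p k|,\qquad|\mathcal E_0|\leq C_*(\Xi+\epsilon\log N)(|\p k|+N|k|).
\]
For $k=P_Nh_M$ we also have $|\p\mathcal E_1|\leq C_*\epsilon(N^{-1}|\p^2k|+\log N\,|\p k|)$.

Apply $P_N$ to the identity for $g'=g$ and subtract the identity for $g'=g_N$. The result is
\[
G_N=[P_N,g_M^{-1}]S(h_M)-(1-P_N)\Ric(g_M)+\mathcal E .
\]
By \eqref{Yud} and locality, $\mathcal E$ obeys the asserted bound. So does the second term, by \eqref{band}. If $K_N$ is the kernel of $P_N$, an integration by parts gives
\[
[P_N,a]\p u(y)=\int\big(\p K_N(y-z)\,(a(z)-a(y))-K_N(y-z)\,\p a(z)\big)u(z)\,dz .
\]
The commutator term is therefore at most $C_*\|\p g_M\|_{L^\infty}Y(M,\tau^+)$, up to a negligible error. This proves the estimate for $j=0$. For $j\geq1$, write
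\[
G_N=P_{C_0N}G_N-(1-P_{C_0N})\Ric(g_N)
\]
and use locality together with \eqref{band}. \qed

\subsection{Estimates on the source - Proof of Lemma \ref{Lemma_source}}

For $m\geq1$ the claim follows from locality, since $\Ric\in H^{m+1}$ near $\overline\Omega_5$.

Let $m=0$. Cut $w$ off outside a neighborhood of $\overline\Omega_5$, so that $w\in H^2(\R^n)$. By locality we may replace $\Ric$ by the tensor with $x$-components $g^{ac}\p_a\p_cw$. By \eqref{Xi} and Morrey's inequality, the entries of $\p\phi$ and of its inverse have modulus of continuity $Cs\log(2+1/s)$. So do the $x$-components of $g^{-1}$. For any such function $a$, the kernel of the commutator shows that
\begin{equation}\label{comm}
\|[P_N,a]u\|_{L^2}\leq C\frac{\log N}N\|u\|_{L^2}.
\end{equation}
We write $\approx$ for equality up to $O(N^{-1}\log N)$ in $L^2$. Below, $\p_a=\p/\p x^a$, and $P_N$ acts on $x$-components as scalar functions of $y$. By \eqref{comm}, the $x$-components of $P_N\Ric$ are $\approx g^{ac}P_N(\p_a\p_cw)$.

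Let $p_c=\p_cw$. Again by \eqref{comm}, $\p_aP_Np_c\approx P_N(\p_a\p_cw)$, and the right hand side is symmetric in $a$ and $c$. So the $1$-form $\omega=(P_Np_c-p_c)\,dx^c$ satisfies $d\omega\approx0$ and $\|\omega\|_{L^2}\leq C/N$. Take its Euclidean Hodge decomposition in $x$, namely $\omega=dz+\omega'$ with $\omega'$ divergence free and $z\in L^{2n/(n-2)}$. Then $\|z\|_{H^1(\Omega_4)}\leq C/N$ and $\p\omega'\approx0$. For $w^N=w+z$ we get
\[
\p_a\p_cw^N=\p_a(P_Np_c-\omega'_c)\approx P_N(\p_a\p_cw),
\]
which proves the lemma. \qed

\subsection{The Bianchi system - Proof of Lemma \ref{Lemma_Bianchi}}

Let $V=\p^mS(\bar g)$, let $W$ be the term $W_m$ of \eqref{cov} for $\bar g$, and let $\bar T=P_\Lambda\Ric(g)$. By Proposition \ref{Prop_loss} and Lemma \ref{Lemma_mon}, every monomial of weight at most $m$ in $\p\bar g$ is bounded in $L^q(\Omega_{5/2})$ for some $q>2$, uniformly in $\Lambda$. If $m\geq1$, factors $\bar T$ are allowed as well. In particular $W$ is bounded in $L^q$. Differentiating one factor costs at most $C\Lambda$, so $\|\p W\|_{L^2(\Omega_{5/2})}\leq C\Lambda$.

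For the smooth metric $\bar g$, the second Bianchi identity and its contraction $\bar\nabla^c\bar R_{abcd}=\bar\nabla_a\bar R_{bd}-\bar\nabla_b\bar R_{ad}$ give, after commuting derivatives,
\begin{equation}\label{Bianchi}
\bar\sigma^a\bar\nabla_aU=\mathcal L\big(\bar\nabla^{m+1}(\bar T-G_\Lambda)\big)+\sum_{i+j=m-1}\bar\nabla^i\bar R*\bar\nabla^j\bar R .
\end{equation}
Here $\bar R=\Riem(\bar g)$, $\bar R_{bd}$ is its Ricci tensor, $*$ denotes contractions with $\bar g$, and $\mathcal L$ is a fixed linear combination of index permutations. The sum is empty if $m=0$. We treat the terms in turn.

\smallskip\noindent\emph{The quadratic terms.} Up to monomials of weight at most $m$, these are products $\p^iS(\bar g)*\p^jS(\bar g)$. We may assume $\tau\geq1$, since $E(\Lambda,1)\leq C$. For $y\in\Omega_\tau$ and $0<s\leq1$, the ball $B'$ of radius $s/2$ about $(1-s)y$ lies in $\Omega_\tau$, by convexity. Averaging Taylor's formula over $B'$, as in \cite[Ch.~4]{BS}, gives for $i<m$
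\[
|\p^iS(\bar g)(y)|\leq\Big|\int\psi\,S(\bar g)\Big|+Cs^{m-i}\,\mathsf M(y).
\]
Here $\psi\in C_c^\infty(B')$ satisfies $|\p\psi|\leq Cs^{-n-i-1}$, and $\mathsf M$ is the Hardy--Littlewood maximal function of $\one_{\Omega_\tau}|V|$. Since $S(\bar g)$ is a derivative of $\p\bar g$, which is bounded in $BMO$, the integral is at most $Cs^{-i-1}$. We optimize in $s$, as in \cite{Hed}, by taking $s=(1+\mathsf M)^{-1/(m+1)}$. Then
\[
|\p^iS(\bar g)|\leq C(1+\mathsf M)^{(i+1)/(m+1)}.
\]
Each product is thus at most $C(1+\mathsf M)$, and its $L^2(\Omega_\tau)$ norm is at most $C(1+E(\Lambda,\tau))$.

\smallskip\noindent\emph{Passing from $\bar g$ to $g$.} We have $|\Gamma-\bar\Gamma|\leq C(1+|\p h_\Lambda|)$. Since $\p g\in BMO$, the mean of $|\p h_\Lambda|^2$ over every ball of radius $1/\Lambda$ is bounded. If $u=P_{2\Lambda}u$, then $|u|^2\leq C|K_{2\Lambda}|*|u|^2$. By Fubini's theorem, up to a negligible error,
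\begin{equation}\label{BMO}
\|(\Gamma-\bar\Gamma)u\|_\tau\leq C\|u\|_{\tau^+}.
\end{equation}
This applies to $V$. The product $(\Gamma-\bar\Gamma)W$ is bounded in $L^2$ by H\"older's inequality. Moreover
\[
|(\sigma^a-\bar\sigma^a)\bar\nabla_aU|\leq C\Lambda^{-1}\big(|\p V|+|\p W|+\log\Lambda\,|U|\big).
\]
Hence $\sigma^a\nabla_aU-\bar\sigma^a\bar\nabla_aU$ is at most $C(1+E(\Lambda,\tau^+))$ in $L^2(\Omega_\tau)$. In $x$-coordinates $\Gamma$ is bounded, so $\D U=\sigma^a\nabla_aU+O(|U|)$. All of these terms are included in $f$.

\smallskip\noindent\emph{The error $G_\Lambda$.} By \eqref{ell}, $g_{2M}-g_M$ is obtained from $\p^mS(g_{4M})$ by a multiplier of order $-m-2$ supported in $M\leq|\xi|\leq4M$. Summing over $M\geq\Lambda/C_0$, we get
\[
Y(\Lambda/C_0,\tau)\leq C\sum_{M}M^{-m-1}\big(1+E(4M,\tau^+)\big)\leq C\Lambda^{-m-1}\big(1+E^*(\Lambda,\tau^+)\big).
\]
Let $k_0=\bar\nabla^mG_\Lambda$. Since $|\p^i\bar\Gamma|\leq C\Lambda^{i+1}$, Lemma \ref{Lemma_cons} gives
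\[
\|k_0\|_\tau\leq C\Lambda^{-1}\log\Lambda\,\big(1+E^*(\Lambda,\tau^+)\big).
\]
In $x$-coordinates, $\bar\nabla k_0=\p k_0+O((1+|\Gamma-\bar\Gamma|)|k_0|)$. The first term goes into $\p_ak^a$. The second is bounded in $L^2$, by \eqref{Yud}, \eqref{apriori} and the crude bound $\|k_0\|_{L^4}\leq C\Lambda^{m+2}$.

\smallskip\noindent\emph{The source.} If $m\geq1$, then $\bar\nabla^{m+1}\bar T$ is $\p^{m+1}\bar T$ plus monomials of weight at most $m$. It is therefore bounded in $L^2$, and we take $F_0=0$.

If $m=0$, then by \eqref{BMO}, $\bar\nabla\bar T$ equals the $x$-derivative $\p\bar T$ up to a term bounded in $L^2$. Insert $\bar T=g^{ac}\p_a\p_cw^\Lambda+r^\Lambda$ from Lemma \ref{Lemma_source}. The term $\p r^\Lambda$ goes into $\p_ak^a$. Let $z=\mathcal L(\p w^\Lambda)$ and $F_0=\sigma^b\p_bz$. Since $g$ is Lipschitz, \eqref{square} gives
\[
\mathcal L\big(\p(g^{ac}\p_a\p_cw^\Lambda)\big)=\p_a(g^{ac}\p_cz)+O(|\p^2w^\Lambda|)=\D F_0+O(|\p^2w^\Lambda|).
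\]
Both $F_0$ and the error are bounded in $L^2$. \qed

\section{Proof of Theorem \ref{ThmMain}}\label{Sec_main}

We return to the spacetime $(\M,g)$. Normalize the metric near a given point as in \eqref{normal}. Proposition \ref{Prop_gauge} and Lemma \ref{Lemma_ell}(i) then show that the point lies outside $\Sigma_m$ exactly when it admits coordinates with $g\in H^{m+2}$. In these coordinates $\Gamma\in H^{m+1}$, by Lemma \ref{Lemma_mon}. This proves the second assertion. For the first we need the following lemma.

\begin{Lemma}\label{Lemma_cross}
Assume $(H_m)$. Let $\psi$ be a $C^1$ function near $q$ with $d\psi(q)$ timelike. If $\Sigma_m$ does not meet $\{\psi<\psi(q)\}$ near $q$, then $q\notin\Sigma_m$.
\end{Lemma}

\begin{proof}
We use induction on $m$. For $m\geq1$, $(H_m)$ implies $(H_{m-1})$. When $m=1$ this is a case of Lemma \ref{Lemma_shock}, whose proof is independent of this section. Since $\Sigma_{m-1}\subset\Sigma_m$, we may assume that $\Riem\in H^{m-1}_\nabla$ near $q$ when $m\geq1$.

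Take a chart at $q$, namely the one given by $(H_0)$ if $m=0$. After an affine change of coordinates, $q=(3/2,0)$, $g(q)=\eta$, and $d\psi(q)$ is a positive multiple of $dx^0$. Dilate about $q$ by a large factor, and multiply $g$ by the constant that restores $g(q)=\eta$. This preserves the connection, the Ricci tensor and $(H_m)$. After a cutoff outside $B_{30}$ it gives \eqref{normal}. It also places $B_{30}\cap\{x^0<5/4\}$ inside $\{\psi<\psi(q)\}$. Theorem \ref{Thm_local} now applies, and $q\in\Omega_2$.
\end{proof}

Let $q\in\Sigma_m$. Take a closed coordinate ball $\bar B$ about $q$ on which $dx^0$ is timelike. Take a continuous function $\theta\geq0$, supported in the interior of $\bar B$, with $\theta=1$ near $q$. Define
\[
\mathcal F(x)=\theta(x)\,\{v:\ v^0=1,\ g_x(v,v)\leq0\},\qquad K=\Sigma_m\cap\bar B .
\]
Suppose the hypothesis of Theorem \ref{Thm_viab} fails for a proximal normal $\nu$ at some $x\in K$. Then $\theta(x)>0$, and $\nu$ is positive on one half of the causal cone at $x$. So $\nu$ is a timelike covector. For small $s$, the function $\psi(z)=|z-x-s\nu|^2$ satisfies the hypotheses of Lemma \ref{Lemma_cross} at $x$. This contradicts $x\in\Sigma_m$.

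Theorem \ref{Thm_viab} therefore applies to $\mathcal F$, and in the same way to $-\mathcal F$. Thus from every point of $\Sigma_m$ issue a future directed and a past directed causal curve in $\Sigma_m$. Extend them maximally within $\Sigma_m$. An endpoint would belong to the closed set $\Sigma_m$, and the curve could be continued from it. So the resulting curve is inextendible. \qed

\section{Applications to Shock Waves and the Initial Value Problem}\label{Sec_appl}

\subsection{Shock wave sources}

The class \eqref{shock} contains the usual picture of a shock collision. Suppose finitely many fronts meet only on a spacelike hypersurface $\{t=0\}$, and on each side of it they are disjoint and ordered. Suppose each front is part of a timelike $C^{1,1}$ hypersurface, and between consecutive fronts $T$ is the restriction of a field in $H^1\cap L^\infty$. Writing $T$ on each side of $\{t=0\}$ as a telescoping sum over the fronts gives terms of the form \eqref{shock}.

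\begin{Lemma}\label{Lemma_shock}
In any chart, a function of the form \eqref{shock} is locally equal to $g^{ab}\p_a\p_bw$ for some $w\in H^2$.
\end{Lemma}

\begin{proof}
Project a timelike vector field orthogonally to $\nabla\varphi$. This gives a timelike Lipschitz field $u$ with $u(\varphi)=0$. Hence $A=B\,\one_{\{\varphi>0\}}$ is bounded and $u(A)\in L^2$. After a linear change of coordinates and a rescaling of $t$, we have $g=\eta$ and $dt=dx^0$ at the given point. We may take $u^0>0$. Cut $A$ off to a small ball. Outside this ball, modify $g$, $u$ and $t$ so that $g$, $u$ and $dt$ stay close to their values at the center and equal those values outside a compact set.

Mollify $g$, $A$ and $t$ at scale $\delta$, keeping the same letters. Replace $\one_{\{t>0\}}$ by $\mu(t)$, where $\mu$ increases smoothly from $0$ to $1$ on $[-\delta,\delta]$. By Friedrichs' lemma and the boundedness of $A$,
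\begin{equation}\label{Abound}
\int|u(A)|^2+(1+\mu'(t))|A|^2\,dx\leq C,
\end{equation}
uniformly in $\delta$. Let $F=A\mu(t)$, and let $w$ be the retarded solution of $g^{ab}\p_a\p_bw=F$. Then $p_c=\p_cw$ satisfies $\p_a(g^{ab}\p_bp_c)=\p_cF+O(|\p^2w|)$.

Multiply this by $\omega\,u(p_c)$, where $\omega=e^{-\lambda t-\mu(t)}$ and $\lambda\geq1$. Sum over $c$ and integrate. Since $u$ and $dt$ are uniformly timelike, the usual energy identity gives
\[
\int\omega(\lambda+\mu')|\p^2w|^2\leq C\int\omega|\p^2w|^2+C\Big|\sum_c\int\omega u^a\,\p_cF\,\p_ap_c\Big| ,
\]
with $C$ independent of $\lambda$. Two integrations by parts exchange the derivatives $\p_a$ and $\p_c$:
\[
\int\omega u^a\p_cF\,\p_ap_c=\int\omega\,u(F)\,\p_cp_c+\int F\big(\p_a(\omega u^a)\,\p_cp_c-\p_c(\omega u^a)\,\p_ap_c\big).
\]
The right hand side is at most $C\int\omega\big(|u(A)|+(\lambda+\mu')|A|\big)|\p^2w|$. Fix $\lambda$ large, and use the Cauchy--Schwarz inequality and \eqref{Abound}. We find that $\int\omega|\p^2w|^2$ is bounded uniformly in $\delta$. As $w$ vanishes in the past, it is bounded in $H^2_\loc$. A weak limit as $\delta\to0$ is the required function.
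\end{proof}

\subsection{The initial value problem}

\begin{proof}[Proof of Theorems \ref{Thm1} and \ref{Thm2}]
The Einstein equations read $\Ric=\kappa\big(T-\frac{{\rm tr}\,T}{n-2}\,g\big)$. So $\Ric$ inherits each hypothesis made on $T$. In all cases $(H_m)$ holds, by Lemma \ref{Lemma_shock} when $m=0$. If $\Sigma_m$ were nonempty, Theorem \ref{ThmMain} would give an inextendible causal curve in $\Sigma_m$. This curve meets the Cauchy hypersurface, which is disjoint from $\Sigma_m$. Hence $\Sigma_m$ is empty.
\end{proof}

Reintjes and Temple \cite[Sec.~8]{RT1} point out that the Cauchy problem can assign to a solution less regularity than it really has, because of the coordinates used. Theorem \ref{Thm1} shows that among Lipschitz solutions with regular sources this deficit can always be removed. The regularity that the curvature has initially is recovered, at the optimal level, throughout the development.

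\subsection{Sharpness}

Let $n=4$, with coordinates $(u,v,z_1,z_2)$, and write $u_+=\max\{u,0\}$. Penrose's impulsive wave \cite{Pen},
\[
g=-2\,du\,dv+(1+u_+)^2dz_1^2+(1-u_+)^2dz_2^2,\qquad u<1,
\]
is a Lipschitz vacuum metric with $R_{u1u1}=-\delta(u)$. Here $\Sigma_m=\{u=0\}$ for every $m$. So the initial hypothesis cannot be dropped, and the curves in Theorem \ref{ThmMain} cannot be required to be timelike.

Next consider
\[
g=-2\,du\,dv+e^{2\psi}dz_1^2+e^{-2\psi}dz_2^2,\qquad\psi=\alpha(v)\,u_+^{m+3/2},
\]
where $\alpha$ is smooth, vanishes for $v\leq0$, and is positive for $v>0$. This metric is of class $C^{m+1}$ and is flat for $v<0$. Its nonzero Ricci components are $-2\,\p_a\psi\,\p_b\psi$ for $a,b\in\{u,v\}$, and $\pm2e^{\pm2\psi}\psi_{uv}$ in the directions $z_1$ and $z_2$. Thus $\Ric$ is continuous and lies in $H^s_\loc$ for every $s<m+1$. On the other hand,
\[
R_{u1u1}=-e^{2\psi}(\psi_{uu}+\psi_u^2),
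\]
and the $m$-th $u$-derivative of this component behaves like $\alpha(v)u_+^{-1/2}$. Hence $\Sigma_m=\{u=0,\ v\geq0\}$. A causal curve in this set runs along $\p_v$ and cannot be continued within it past $v=0$. So the order $m+1$ required of the source cannot be lowered to any smaller Sobolev order.

\section*{Conclusions}

For Lipschitz solutions of the Einstein equations, optimal regularity in the spaces $H^m$ is decided by the source and by the curvature near one Cauchy hypersurface. The restriction to $p=2$ is natural, since the wave equation in more than one space dimension does not propagate $L^p$ regularity for other $p$ \cite{Lit}. We have not treated metrics below Lipschitz regularity. Nor have we treated general fluid solutions of bounded variation, which may have infinitely many fronts. For those, Theorem \ref{ThmMain} reduces the question of $H^2$ regularity to verifying $(H_0)$, a property of the scalar wave equation.

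\begin{thebibliography}{99}

\bibitem{And1} M. T. Anderson, \emph{Regularity for Lorentz metrics under curvature bounds}, J. Math. Phys. 44 (2003), 2994--3012.

\bibitem{And2} M. T. Anderson, \emph{Cheeger--Gromov theory and applications to general relativity}, arXiv:gr-qc/0208079.

\bibitem{BC} H. Bahouri and J.-Y. Chemin, \emph{\'Equations de transport relatives \`a des champs de vecteurs non-lipschitziens et m\'ecanique des fluides}, Arch. Rational Mech. Anal. 127 (1994), 159--181.

\bibitem{Bony69} J.-M. Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier 19 (1969), 277--304.

\bibitem{Bony81} J.-M. Bony, \emph{Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981), 209--246.

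\bibitem{Braun} M. Braun, \emph{$p$-Harmonic gauge and the regularity of spacetime isometries}, arXiv:2611.29643.

\bibitem{BS} S. C. Brenner and L. R. Scott, \emph{The Mathematical Theory of Finite Element Methods}, 3rd ed., Springer, 2008.

\bibitem{Chen} B.-L. Chen, \emph{Local regularity of spacetimes under Ricci curvature and Lie derivative conditions}, arXiv:2510.09946.

\bibitem{CL} B.-L. Chen and P. G. LeFloch, \emph{Local foliations and optimal regularity of Einstein spacetimes}, J. Geom. Phys. 59 (2009), 913--941.

\bibitem{CB} Y. Choquet-Bruhat, \emph{General Relativity and the Einstein Equations}, Oxford University Press, 2009.

\bibitem{CLSW} F. H. Clarke, Yu. S. Ledyaev, R. J. Stern and P. R. Wolenski, \emph{Nonsmooth Analysis and Control Theory}, Springer, 1998.

\bibitem{CoLe} F. Colombini and N. Lerner, \emph{Hyperbolic operators with non-Lipschitz coefficients}, Duke Math. J. 77 (1995), 657--698.

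\bibitem{DK} D. DeTurck and J. Kazdan, \emph{Some regularity theorems in Riemannian geometry}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981), 249--260.

\bibitem{GT} J. Groah and B. Temple, \emph{Shock-wave solutions of the Einstein equations with perfect fluid sources: existence and consistency by a locally inertial Glimm scheme}, Mem. Amer. Math. Soc. 172 (2004), no. 813.

\bibitem{Hed} L. I. Hedberg, \emph{On certain convolution inequalities}, Proc. Amer. Math. Soc. 36 (1972), 505--510.

\bibitem{Israel} W. Israel, \emph{Singular hypersurfaces and thin shells in general relativity}, Nuovo Cimento B 44 (1966), 1--14.

\bibitem{KR} S. Klainerman and I. Rodnianski, \emph{On the breakdown criterion in General Relativity}, J. Amer. Math. Soc. 23 (2010), 345--382.

\bibitem{KRS} S. Klainerman, I. Rodnianski and J. Szeftel, \emph{The bounded $L^2$ curvature conjecture}, Invent. Math. 202 (2015), 91--216.

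\bibitem{Lit} W. Littman, \emph{The wave operator and $L_p$ norms}, J. Math. Mech. 12 (1963), 55--68.

\bibitem{LR} J. Luk and I. Rodnianski, \emph{Local propagation of impulsive gravitational waves}, Comm. Pure Appl. Math. 68 (2015), 511--624.

\bibitem{Nir} L. Nirenberg, \emph{An abstract form of the nonlinear Cauchy--Kowalewski theorem}, J. Differential Geom. 6 (1972), 561--576.

\bibitem{Pen} R. Penrose, \emph{The geometry of impulsive gravitational waves}, in General Relativity (Papers in Honour of J. L. Synge), Clarendon Press, 1972, 101--115.

\bibitem{RT0} M. Reintjes and B. Temple, \emph{No regularity singularities exist at points of general relativistic shock wave interaction between shocks from different characteristic families}, Proc. R. Soc. A 471 (2015), 20140834.

\bibitem{RT1} M. Reintjes and B. Temple, \emph{Optimal metric regularity in General Relativity follows from the RT-equations by elliptic regularity theory in $L^p$-spaces}, arXiv:1808.06455.

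\bibitem{RT2} M. Reintjes and B. Temple, \emph{On the optimal regularity implied by the assumptions of geometry I: Connections on tangent bundles}, arXiv:1912.12997.

\bibitem{RT3} M. Reintjes and B. Temple, \emph{The essential regularity of singular connections in geometry}, arXiv:2412.08928.

\bibitem{Stein} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.

\bibitem{Wang} Q. Wang, \emph{Improved breakdown criterion for Einstein vacuum equations in CMC gauge}, Comm. Pure Appl. Math. 65 (2012), 21--76.

\bibitem{Yud} V. I. Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963), 1032--1066.

\end{thebibliography}

\end{document}
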